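# Wave chaos on a torus with point scatterers and infinitely thin horns

Claude

*Autonomous unpublished manuscript*

## 0. Introduction

In 1990 P. Šeba [Seb] proposed that point scatterers, which do not affect the classical motion, can make an integrable quantum system chaotic; see also [AS]. Three conjectures, first made for classically chaotic systems, say what quantum chaos should look like at high energy:

- the levels are locally distributed like the eigenvalues of a large random matrix [BGS];
- the values of the eigenfunctions are Gaussian [Ber];
- the scattering matrix between attached leads follows a circular ensemble [BS] or, for imperfect contacts, the Poisson kernel [Bro].

One scatterer is not enough. The predicted level statistics are then intermediate [BoGS], and the eigenfunctions need not be Gaussian [KU]. Numerical and semiclassical studies indicate that random-matrix behaviour sets in as the number of scatterers grows [CS], [LMW].

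J. Brüning and V. Geyler [BG] gave an exact framework for the third conjecture. They attach half-lines ("horns") to a compact manifold and express the scattering matrix through the Krein $\mathcal Q$-function. They recall the connection between horns and chaos found by M. Gutzwiller [Gut], but the statistics of their scattering matrix remained unknown. The rigorous work on point scatterers concerns mainly the distribution of eigenfunctions in phase space and the position of the new levels relative to the old ones [RU1], [RU2], [Yes], [Ver].

This paper proves all three statements for a flat three-dimensional torus with Aharonov–Bohm fluxes and $N$ point scatterers. The shape of the torus, the fluxes and the points are random, and the boundary conditions do not depend on the energy. We let the energy tend to infinity, and then $N$. In this limit the levels converge to the sine process of the Gaussian unitary ensemble, and the eigenfunction values become independent complex Gaussians (Theorem 2). The scattering matrix converges in law to the Poisson kernel, which for one value of the coupling is the Haar measure on $U(n)$ (Theorem 3). With infinitely many scatterers a single limit suffices: Theorem 4 gives a random self-adjoint operator whose levels converge to the sine process as the energy grows. Nothing is assumed about the unperturbed spectrum; in particular, the Berry–Tabor conjecture is not used. The case of time-reversal symmetry and the case of one prescribed torus are not treated.

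To my knowledge, these statistics have not been proved before for a Schrödinger operator on a compact manifold of dimension greater than one at high energy. The closest result I know is that of B. Valkó and B. Virág [VV] for discrete operators on long boxes with vanishing noise. The universality theory for random matrices [EY], [BY] does not apply here, because a scatterer couples to all plane waves through only three random numbers and there is no Gaussian component.

The main step is therefore a universality theorem (Theorem 1) for vectors of which only the moments up to order six are known. We insert the scatterers one at a time and follow the resolvent along characteristics, as is done for Dyson Brownian motion in [HL], [SW]. A self-improving expansion and a positivity argument show that the eigenfunctions become Gaussian. The last scatterers then act as steps of the bead process [NV], which can be solved exactly [Met].

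Sec. 1 collects known facts. Sec. 2 defines the operators and reduces them to finite matrices. Sec. 3 is devoted to these matrices, Sec. 4 contains the main results, and Sec. 5 gives examples.

## 1. Preliminaries

Scalar products are linear in the second argument. Unless stated otherwise, $z\in\mathbb C^+$ and $\eta=\operatorname{Im}z$.

Let $H$ be a Hermitian operator on a subspace of $\mathbb C^M$, and let $G(z)$ be its resolvent, extended by zero. For *test vectors* $X_1,\dots,X_n\in\mathbb C^M$ put
$$m(z)=\operatorname{tr}G(z),\qquad \Gamma_{ab}(z)=\langle X_a,G(z)X_b\rangle .$$
The spectral theorem gives
$$\|GX_a\|^2=\|G^*X_a\|^2=\eta^{-1}\operatorname{Im}\Gamma_{aa},\qquad \|G\|_{HS}^2=\eta^{-1}\operatorname{Im}m, \tag{1}$$
$$|\Gamma_{ab}^{(j)}|\le j!\,\eta^{-j}(\operatorname{Im}\Gamma_{aa}\operatorname{Im}\Gamma_{bb})^{1/2},\qquad |m^{(j)}|\le j!\,\eta^{-j}\operatorname{Im}m\qquad(j\ge1). \tag{2}$$
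Hence $\log|\Gamma_{aa}|$ and $\log\operatorname{Im}\Gamma_{aa}$ are Lipschitz in the hyperbolic metric. We call this Harnack's inequality.

To *insert* a vector $v$ with parameter $h\in\mathbb R$ means to replace $G$ by
$$G-\frac{Gvv^*G}{\langle v,Gv\rangle-h}. \tag{3}$$
For $h=0$ this is the resolvent of the compression of $H$ to $v^\perp$. For $h\neq0$ it is the resolvent of a rank-one perturbation. An insertion changes $m(z)$ by at most $1/\eta$. Suppose that a group of test vectors, forming the second block of $\Gamma$, is inserted with a diagonal matrix $B$ of parameters. In any order of insertion, the result is
$$\Gamma\mapsto\Gamma_{11}-\Gamma_{12}(\Gamma_{22}-B)^{-1}\Gamma_{21},\qquad m\mapsto m-\partial_z\log\det(\Gamma_{22}-B). \tag{4}$$
Here $\|(\Gamma_{22}-B)^{-1}\|\le\|(\operatorname{Im}\Gamma_{22})^{-1}\|$ for every $B$.

More generally, a *spectral pair* is a pair $(m,\Gamma)$ of analytic functions on $\mathbb C^+$ with
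$$\operatorname{Im}m=\sum_i\operatorname{Im}\frac1{\mu_i-z},\qquad \operatorname{Im}\Gamma=\sum_i x_ix_i^*\operatorname{Im}\frac1{\mu_i-z},$$
where $(\mu_i)$ is a discrete real sequence and $x_i\in\mathbb C^n$. Its *marked spectrum* is the pair of measures $\big(\sum\delta_{\mu_i},\sum x_ix_i^*\delta_{\mu_i}\big)$. We use locally uniform convergence for spectral pairs and vague convergence for marked spectra. The first implies the second.

Let $\mathcal S_\infty$ be the sine process, that is, the determinantal process with kernel $\sin\pi(x-y)/\pi(x-y)$. Let $\mathcal M_\infty$ be $\mathcal S_\infty$ marked with independent standard complex Gaussian vectors $x_i$.

We write $\operatorname{dist}$ for the Prokhorov distance between laws. Two tight sequences of random elements are *equivalent* if this distance tends to zero. A sequence of random spectral pairs, indexed by $N$, is *regular* if for every $\epsilon>0$
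$$\lim_{Y\to\infty}\limsup_{N\to\infty}\mathbb P\big(|m(iY)-i\pi|+\|\Gamma(iY)-i\pi I\|>\epsilon\big)=0 .$$
A regular sequence is tight.

**Theorem A** [Fre]. *If a real martingale starts at zero, has increments bounded by $b$, and has total conditional variance at most $V$, then its final value exceeds $u$ in modulus with probability at most $2\exp\big(-u^2/(2V+2bu/3)\big)$.*

**Theorem B** [Met]. *Let $H$ have simple eigenvalues $\lambda_1,\dots,\lambda_M$, and put $P(z)=\prod(z-\lambda_j)$. The eigenvalues of the compression of $H$ to the orthogonal complement of $l<M$ independent standard complex Gaussian vectors form a determinantal process with kernel*
$$K(x,y)=\sum_{\lambda_j>y}\frac{(\lambda_j-y)^{l-1}}{(l-1)!}\;\partial_x^l\,\frac{P(x)}{(x-\lambda_j)P'(\lambda_j)} .$$

**Proposition C** [Bro], [Ner], [For]. *Let $U_M$ be Haar distributed on $U(M)$, and put $K_M=i(I+U_M)(I-U_M)^{-1}$. The upper left $n\times n$ block of $K_M$ has the law of $K_n$. The eigenangles of $U_M$, multiplied by $M/2\pi$, converge to $\mathcal S_\infty$. Moreover, $\mathbb E|\operatorname{tr}U_M^j|^2=\min(j,M)$ for $j\ge1$.*

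The next lemma is close to arguments in [AW].

**Lemma 1.** *Two regular sequences with equivalent marked spectra are equivalent. If the marked spectra of a regular sequence converge in law to $\mathcal M_\infty$, then $\Gamma(0)$ converges in law to $\pi K_n$.*

**Proof.** Let $\chi$ be a continuous compactly supported function with $0\le\chi\le1$ and $\chi=1$ on $[-1,1]$. For $|z|\le Y\le R/2$ we have
$$\Big\|\Gamma(z)-\Gamma(iY)-\sum_i\chi\Big(\frac{\mu_i}R\Big)x_ix_i^*\Big(\frac1{\mu_i-z}-\frac1{\mu_i-iY}\Big)\Big\|\le\frac{CY}{R}\,\|\operatorname{Im}\Gamma(iR)\| ,$$
and similarly for $m$. Take first $Y$ and then $R$ large. By regularity, the pair is approximated in probability by a continuous function of its marked spectrum. This proves the first claim. The approximation also holds at $z=0$, and $\mathcal S_\infty$ almost surely has no point there. Hence the limit law of $\Gamma(0)$ is the same for all regular sequences converging to $\mathcal M_\infty$.

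To identify this law, take $H=(M/\pi)K_M^{-1}$ and $X_a=\sqrt M e_a$, and let $M\to\infty$. The marked spectra converge to $\mathcal M_\infty$, and $\Gamma(0)$ has the law of $\pi K_n$. With $y=\pi Y/M$,
$$G(iY)=\frac{i\pi}M\,\frac{I+U_M}{(1+y)I-(1-y)U_M}.$$
Expanding in powers of $U_M$, we find that $m(iY)$ has mean $i\pi/(1+y)$ and variance $O(Y^{-2})$. Given the spectrum, the entries of $\Gamma(iY)-m(iY)I$ have mean square $O(\|G\|_{HS}^2)$. So this sequence is regular. ∎

## 2. Schrödinger operator on a torus with scatterers and horns

Let $W$ be a random $3\times3$ matrix with a bounded density, supported in a compact subset of $GL_3(\mathbb R)$. The support may be an arbitrarily small ball. Let $\mathcal L$ be the lattice dual to $W\mathbb Z^3$, with the convention $p\cdot\ell\in2\pi\mathbb Z$. Put $\mathbb T=\mathbb R^3/\mathcal L$ and denote its volume by $|\mathbb T|$. The flux is $\vartheta=W\theta$, where $\theta$ is uniform in $[0,1]^3$ and independent of $W$.

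Let $H_0=-\Delta$ act on functions with $f(x+\ell)=e^{i\vartheta\cdot\ell}f(x)$ for $\ell\in\mathcal L$. Its eigenfunctions are $e^{ip\cdot x}$, with $p\in W\mathbb Z^3+\vartheta$.

Choose points $q_1,q_2,\dots$ and $q'_1,\dots,q'_n$ independently and uniformly in a fundamental cell. Near such a point $q$ we consider functions of the form
$$f(x)=\frac{a}{4\pi|x-q|}+b+o(1).$$
Given real numbers $\beta_j$, the point perturbation $H_N$ of $H_0$ is defined by the conditions $b=\beta_ja$ at $q_j$, for $1\le j\le N$ [AGHH]. To open the system, attach a horn $\mathbb R_+$, carrying a wave function $f_j$, at each $q'_j$, and impose there
$$b=-\alpha f_j'(0),\qquad f_j(0)=\alpha a, \tag{5}$$
with a fixed $\alpha>0$. This is a condition of Dirichlet type in the sense of [BG].

Fix $k>0$. The mean level density at the energy $k^2$ is $\varrho=k|\mathbb T|/4\pi^2$. Write
$$E=k^2+z/\varrho,\qquad \lambda_p=\varrho(|p|^2-k^2).$$
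Let $Q(z)$ be the $\mathcal Q$-matrix of $H_0$ at the energy $E$ and at the chosen points, multiplied by $4\pi^2/k$. Its off-diagonal entries are $\sum_pe^{ip\cdot(q-q')}/(\lambda_p-z)$, the series converging in $L^2$. All its diagonal entries equal
$$m_*(z)=\frac{i\pi\sqrt E}{k}+\frac{\pi}{k}\sum_{\ell\in\mathcal L\setminus0}e^{-i\vartheta\cdot\ell}\,\frac{e^{i\sqrt E|\ell|}}{|\ell|}. \tag{6}$$

Apply (4) to $(m_*,Q)$, with the points $q_1,\dots,q_N$ as the second block and $B=(4\pi^2/k)\operatorname{diag}(\beta_j)$. By the Krein formula the result is a spectral pair $(m,\Gamma)$ with
$$\mu_i=\varrho(E_i-k^2),\qquad x_i=|\mathbb T|^{1/2}\big(\psi_i(q'_1),\dots,\psi_i(q'_n)\big),$$
where $E_i$ and $\psi_i$ are the eigenvalues and orthonormal eigenfunctions of $H_N$. Denote its marked spectrum by $\mathcal M_{N,k}$, and put $\mathcal S_{N,k}=\sum\delta_{\mu_i}$.

By [BG, Theorem 6], or by substituting plane waves into (5), the scattering matrix is
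$$\Sigma_N(k)=\big(\pi\kappa+i\Gamma(0)\big)\big(\pi\kappa-i\Gamma(0)\big)^{-1},\qquad \kappa=4\pi\alpha^2 . \tag{7}$$

We need two facts about the unperturbed spectrum. The first uses an averaging that goes back to [Ken].

**Lemma 2.** *Locally uniformly in $z$, we have $\limsup_{k\to\infty}\mathbb E|m_*(z)-i\pi|^2\le C/\eta$.*

**Proof.** The first term of (6) tends to $i\pi$. The characters $e^{-i\vartheta\cdot\ell}$ are orthonormal, so the second term has mean square at most $Ck^{-2}/\operatorname{Im}\sqrt E$. Finally, $\operatorname{Im}\sqrt E\sim\eta/(2k\varrho)$. ∎

Call $\{p:|\lambda_p|\le R\}$ the *window*. The second fact is proved by averaging over the shape, in the spirit of [Sar], [Van].

**Lemma 3.** *Fix $R$. With probability tending to one as $k\to\infty$, the equation $p_1+p_2+p_3=p_4+p_5+p_6$ has no solutions in the window except those in which the two triples agree up to order.*

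**Proof.** Put $\omega=p/k$. A point of the window satisfies $\big||\omega|^2-1\big|\le h$, where $h=CRk^{-3}$.

First consider pairs of such points with a given difference $y\in k^{-1}W\mathbb Z^3\setminus0$. The first point lies in the intersection of a spherical shell with a slab, of volume at most $Ch^2/|y|$. Averaging over $\theta$, the expected number of such pairs is at most $Ck^3h^2/|y|$. The sum over $|y|\le\delta$ is at most $CR^2\delta^2$. So we may assume that the points $\omega$ of the window are $\delta$-separated.

After cancellation, a nontrivial solution gives a relation $\sum_{j=1}^{r+1}c_j\omega_j=0$ among distinct points, where $2\le r\le5$ and the $c_j$ are nonzero integers with $|c_j|\le3$. Then $(\omega_1,\dots,\omega_r)$ is $o(1)$-close to the closed null set
$$Z=\Big\{\Big|\sum_{j\le r}c_j\omega_j\Big|=|c_{r+1}|\Big\}\subset(S^2)^r .$$

By periodicity we may take $\theta$ uniform in $[0,\lceil k\rceil]^3$. Then $\omega=W(x+\tau)$ with $x\in k^{-1}\mathbb Z^3$, and $(W,\tau)$ has a bounded density on a compact subset of $\mathbb R^{12}$. The variations of $|\omega|^2$ with respect to $(W,\tau)$ are arbitrary sums of a quadratic and a linear form in $\omega$. On $S^2$ these give all polynomials of degree at most two.

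Such polynomials take arbitrary values at five distinct points of $S^2$. Indeed, no three of the points are collinear, so any four lie on two planes that miss the fifth. Hence the map $(W,\tau)\mapsto(|\omega_j|^2)_{j\le r}$ is a submersion, uniformly over $\delta$-separated tuples near the sphere.

Divide the parameter set into cubes of small side $\epsilon$. In one cube, a given tuple $(x_1,\dots,x_r)$ lies in the window for a set of parameters of measure at most $C_\delta h^r\epsilon^{12-r}$. For large $k$, at most $Ck^{3r}\epsilon^r|Z_{C\epsilon}|$ tuples are relevant, where $|Z_{C\epsilon}|$ is the measure of the $C\epsilon$-neighbourhood of $Z$ in $(S^2)^r$. Summing over the cubes, we bound the probability of a relation by $C_\delta R^r|Z_{C\epsilon}|$. Let $\epsilon\to0$ and then $\delta\to0$. ∎

Now define a finite model. Let $D=\operatorname{diag}(\lambda_p)$ and $v(q)=(e^{-ip\cdot q})_p$, where $p$ runs over the window, and put $m_0(z)=\operatorname{tr}(D-z)^{-1}$. Insert $v(q_1),\dots,v(q_{N-1})$ with parameter $0$, and $v(q_N)$ with parameter $4\pi^2\beta_N/k$. The test vectors $v(q'_a)$ then give a spectral pair $(m^R,\Gamma^R)$.

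**Proposition 1.** *Fix $N$ and $\beta_1,\dots,\beta_{N-1}$. Let $k\to\infty$ and then $R\to\infty$. Then $m_0-m_*$, $m^R-m$ and $\Gamma^R-\Gamma$ tend to zero in probability, locally uniformly in $z$ and uniformly in $\beta_N$.*

**Proof.** By Lemma 2, $m_*(R\zeta)\to i\pi$. Hence $R^{-1}\sum_p\delta_{\lambda_p/R}$ converges vaguely, in probability, to Lebesgue measure. Put $g=m_*-m_0$. For fixed $\delta>0$,
$$g(i\delta R)\to i\pi-\int_{-1}^1\frac{dx}{x-i\delta}=O(\delta).$$
Also $|g'|\le C\operatorname{Im}m_*(iR)/R$ for $|z|\le R/2$. Since $\delta$ is arbitrary, $g\to0$ on compact sets.

The part of an off-diagonal entry of $Q$ coming from $|\lambda_p|>R$ has mean square over the points at most $C\operatorname{Im}m_*(iR)/R$. So $Q$ differs by $o(1)$ from the matrix $\big(\langle v(q),(D-z)^{-1}v(q')\rangle\big)$.

In the same way, $Q(iY)$ is close to $i\pi I$ with high probability when $Y$ is large. By Harnack's inequality, $(\operatorname{Im}Q)^{-1}$ is therefore tight on compact sets. It remains to apply (4), noting that $\beta_j/k\to0$ for $j<N$. ∎

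## 3. Spectral properties of the finite model

In this section we are given, for each $N$, a real diagonal matrix $D$ of arbitrary finite size and a law $\nu$ of a random vector $v$. They satisfy two conditions.

**(I)** On compact subsets of $\mathbb C^+$, $\operatorname{tr}(D-N\zeta)^{-1}=i\pi+o(N^{-1/10})$.

**(II)** Every coordinate has $|v_p|=1$. The expectation $\mathbb E\,v_{p_1}v_{p_2}v_{p_3}\overline{v_{p_4}v_{p_5}v_{p_6}}$ vanishes unless the two triples of indices agree up to order.

Condition (II) gives, for all matrices $A,A'$ and vectors $f$,
$$\mathbb E\,vv^*=I,\qquad \mathbb E|\langle f,v\rangle|^{2j}\le j!\,\|f\|^{2j}\quad(j\le3), \tag{8}$$
$$\mathbb E\langle v,Av\rangle\langle v,A'v\rangle=\operatorname{tr}A\operatorname{tr}A'+\operatorname{tr}AA'-\sum_pA_{pp}A'_{pp}. \tag{9}$$
In particular, $\mathbb E|\langle v,Av\rangle-\operatorname{tr}A|^2\le\|A\|_{HS}^2$.

Let $v_1,v_2,\dots$ be independent with law $\nu$. Let $G_t$ be the resolvent of the compression of $D$ to $\{v_1,\dots,v_t\}^\perp$, and put $m_t=\operatorname{tr}G_t$. The test vectors are independent of the $v_j$ and of one another. Each has either the law $\nu$ or the standard complex Gaussian law $\nu_0$. Put
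$$\gamma^t_{ab}(z)=\langle X_a,G_t(z)X_b\rangle-i\pi\delta_{ab},\qquad \Lambda(z)=\eta^{-2/5}+N^{-1/10}.$$
The conditions are unchanged if $N$ is replaced by $N-s$ with $s$ fixed. Hence the results below hold at time $N-s$ too, with the same constants.

**Proposition 2.** *Fix $n$ and $L\ge1$. With probability at least $1-C\exp(-c\eta_0^{1/40})-o(1)$ as $N\to\infty$,*
$$|\gamma^N_{ab}(z)|\le\Lambda(z),\qquad |m_N(z)-i\pi|\le\Lambda(z) \tag{10}$$
*for all $a,b$ and all $z$ with $\eta_0\le\eta\le N$ and $|\operatorname{Re}z|\le L\eta$. Moreover, $\max_p|G_N(z)_{pp}|\to0$ in probability for each $z$.*

**Proof.** We may assume that $\eta_0$ is large. Put
$$\Omega_t=\{z:\ \eta_0+(N-t)/2\pi\le\eta\le2N-t,\ \ |\operatorname{Re}z|\le L\eta\}.$$
Call $v_{t+1},\dots,v_N$ and the test vectors *free at time $t$*. Let $\mathcal G_t$ be the event that the bounds (10) hold at time $t$, on $\Omega_t$, for all pairs of free vectors.

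*Time zero.* On $\Omega_0$ we have $\eta\asymp N$. By (1) and (8), $\mathbb E|\gamma^0_{ab}|^6\le CN^{-3}$ for $a\ne b$. By analyticity the same bound holds for the supremum over $\Omega_0$. For a vector with law $\nu$ we have $\gamma^0_{aa}=m_0-i\pi$. For a Gaussian vector there is an additional term of mean square $O(1/N)$. There are $O(N^2)$ pairs. So, with probability $1-o(1)$, all these quantities are at most $N^{-1/10}/4$ on $\Omega_0$.

*One step.* Fix $t$, a point $z\in\Omega_t$, and vectors $a,b$ free at time $t$. Put $z_s=z+i(t-s)/\pi$ and $\eta_s=\operatorname{Im}z_s$. Then $z_s\in\Omega_s$, at distance at least $c(t-s)$ from its boundary. In the step from $s$ to $s+1$, write $v=v_{s+1}$ and evaluate everything at time $s$ and at the point $z_{s+1}$.

By (3), the increment of $\Gamma_{ab}$ is $Y_s=-\Gamma_{av}\Gamma_{vb}/\Gamma_{vv}$. Let $\mathcal H_s$ be the event that $|\gamma_{aa}|$, $|\gamma_{bb}|$ and $|m-i\pi|$ are at most $1$. It does not involve $v$. On $\mathcal H_s$, formulas (1), (8) and (9) give
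$$\mathbb E_v\Gamma_{av}\Gamma_{vb}=\gamma'_{ab},\qquad \mathbb E_v|\Gamma_{av}\Gamma_{vb}|^2\le C\eta_s^{-2},\qquad \mathbb E_v|\Gamma_{vv}-m|^2\le C\eta_s^{-1}.$$
Put $\tilde Y_s=Y_s$ if $\mathcal H_s$ holds, $|\Gamma_{vv}|\ge1$ and $|\Gamma_{av}\Gamma_{vb}|\le\Lambda(z_{s+1})^{5/4}$. Otherwise put $\tilde Y_s=0$. Since $\Lambda^{5/4}\ge\eta^{-1/2}$, the Cauchy–Schwarz and Chebyshev inequalities give, on $\mathcal H_s$,
$$\mathbb E_v\tilde Y_s=-\gamma'_{ab}/m+O(\eta_s^{-3/2}). \tag{11}$$

On $\mathcal G_s$ we have $\tilde Y_s=Y_s$, because by (2) the values at $z_s$ and at $z_{s+1}$ differ by $O(1/\eta_s)$. Taylor's formula and (2) then yield
$$\gamma^{s+1}_{ab}(z_{s+1})-\gamma^s_{ab}(z_s)=(\tilde Y_s-\mathbb E_v\tilde Y_s)+\Big(\frac1{i\pi}-\frac1m\Big)\gamma'_{ab}+O(\eta_s^{-3/2}). \tag{12}$$

The same formula holds for $m$ in place of $\Gamma_{ab}$. In that case the increment is $Y_s=-\Gamma'_{vv}/\Gamma_{vv}$, which is at most $1/\operatorname{Im}z_{s+1}$ in modulus. The analogue of (11) follows from (9) and the identity
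$$mY_s+m'=(m'-\Gamma'_{vv})+Y_s(m-\Gamma_{vv}).$$

*Summation.* Suppose that $\mathcal G_0,\dots,\mathcal G_{t-1}$ hold. By Cauchy's estimate in $\Omega_s$, the middle term of (12) is at most $C\Lambda(z_s)^2/(t-s)+C\eta_s^{-2}$. Hence the last two terms of (12), summed over $s$, are at most
$$C\big(\eta^{-4/5}\log\eta+N^{-1/5}\log N+\eta^{-1/2}\big)\le\Lambda(z)/4 .$$

The first terms sum to a martingale, whether or not the events $\mathcal G_s$ hold. Its increments are at most $2\Lambda(z)^{5/4}$, and its total conditional variance is at most $C/\eta\le C\Lambda(z)^{5/2}$. By Theorem A it exceeds $\Lambda(z)/4$ with probability at most $C\exp(-c\eta^{1/40})$.

Take a net of mesh one in each $\Omega_t$. For $\eta\in[y,2y]$ there are $O(y)$ relevant times, $O(y^2)$ net points and $O(y^2)$ pairs of free vectors. So, outside an event of probability $C\exp(-c\eta_0^{1/40})$, all these martingales obey the bound. Then $\mathcal G_0,\dots,\mathcal G_{t-1}$ imply the bound $\frac34\Lambda$ on the net at time $t$, and (2) gives $\mathcal G_t$. This proves (10) by induction.

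*Diagonal entries.* Take $t=N$ and $z=i\eta_0$, and put $y_s=G_s(z_s)_{pp}$. Set the process to zero from the first step at which $|m-i\pi|>2\Lambda$ or $|\Gamma_{vv}|<1$. Repeat the computation of (11) and (12), using $\|Ge_p\|^2\le C|y_s|/\eta_s$ and no cutoff on the numerator. The increment has conditional mean at most $C|y_s|\Lambda(z_s)/\eta_s$ and conditional mean square at most $C|y_s|^2/\eta_s^2$. These factors are summable over $s$, so $\mathbb E|y_N|^2\le C|y_0|^2$.

The sum of $|y_0|^2$ over $p$ is $O(1/N)$, and the process is never set to zero on $\bigcap\mathcal G_s$. Since $\eta_0$ is arbitrary, Harnack's inequality finishes the proof. ∎

The next proposition is the central point. It shows that the eigenvectors cannot distinguish $\nu$ from the Gaussian law.

**Proposition 3.** *The marked spectra of $G_N$ formed with $n$ test vectors of law $\nu$ are equivalent to those formed with $n$ Gaussian test vectors.*

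**Proof.** Here $\eta$ is a large real parameter. Extend $\gamma$ to the lower half-plane by $\gamma_{ab}(\bar z)=\overline{\gamma_{ba}(z)}$. For $0<\rho<1$, let $\mathcal D(\eta,\rho)$ be the union of the two discs $|z\mp i\eta|\le\rho\eta$.

A *monomial of degree $d$* is a product $P=\prod_{j=1}^d\gamma_{a_jb_j}(z_j)$ with $z_j\in\mathcal D(\eta,\rho)$. When taking its expectation, we replace by zero any factor of modulus greater than one. Let $\Delta_t(P)$ be the difference between these expectations at time $t$ for two assignments of the laws $\nu,\nu_0$ to the test vectors. Put
$$\Xi_d(\eta,\rho)=\sup\ \limsup_{N\to\infty}|\Delta_{N-s}(P)| ,$$
the supremum being over $s\ge0$, monomials of degree $d$, and assignments. Then $\Xi_0=0$, and we put $\Xi_{-1}=0$. By Proposition 2,
$$\Xi_d(\eta,\rho)\le C_{d,\rho}\,\eta^{-2d/5-\theta}\qquad\text{for all }d\text{ and }\rho \tag{13}$$
holds with $\theta=0$. We show that (13) for $\theta$ implies (13) for $\theta+1/5$.

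*Expansion of one step.* Let $t=N-s-1$ and $v=v_{t+1}$, and fix $\rho'\in(\rho,1)$. Let $\mathcal E$ be the event that the bounds (10) hold at time $t$ on $\mathcal D(\eta,\rho')$, with $v$ counted among the test vectors. As $N\to\infty$, its complement has probability $O(\eta^{-\infty})+o(1)$. On $\mathcal E$,
$$\gamma^{t+1}_{ab}=\gamma_{ab}-\frac{\gamma_{av}\gamma_{vb}}{\pm i\pi+\gamma_{vv}} ,$$
where the sign is that of $\operatorname{Im}z$.

Substitute this into $P$ and expand up to a large degree $d_*$. The remainder is $O(\eta^{-2d_*/5})$. The term of degree $d$ is $P$ at time $t$. The terms of degree at least $d+3$ are monomials with one more test vector, namely $v$.

We average the terms of degrees $d+1$ and $d+2$ over $v$. The conditions that $\mathcal E$ imposes on $v$ can be dropped at a cost $O(\eta^{-\infty})+o(1)$. This follows from Hölder's inequality, since on the remaining event $\gamma_{av}$ and $\gamma_{vb}$ are bounded in $L^6(\nu)$ and $\gamma_{vv}$ is bounded in $L^2(\nu)$.

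The diagonal sum in (9) is bounded on that event and tends to zero in probability. Indeed, $\max_p|G_{pp}|\to0$, and by (1) and (8)
$$\mathbb E_X\sum_p|(GX)_p|^4\le C\eta^{-2}\,|\operatorname{Im}m|\,\max_p|G_{pp}| .$$
The same holds with $G^*$ in place of $G$. So this sum may be omitted. There remain three kinds of terms.

(a) One factor $\gamma_{ab}$ is replaced by $\gamma_{av}\gamma_{vb}$. With its coefficient, the average is $\pm(i/\pi)\gamma'_{ab}$. Let $P^+$ be $P$ with every $z_j$ moved by $1/\pi$ away from the real axis. Then $P$ together with these terms is the first-order Taylor polynomial of $P^+$. By Cauchy's formula, the Taylor remainder is an integral of monomials of degree $d$ against a measure of mass $O(\eta^{-2})$.

(b) One factor is replaced by $\gamma_{av}\gamma_{vb}\gamma_{vv}$. By (9) the average is $\gamma'_{ab}\,(m\mp i\pi)+\frac12\gamma''_{ab}$. Write $m\mp i\pi$ as the average of $\gamma_{cc}$ over a new test vector $X_c$. Cauchy's formula then gives monomials of degree $d+1$ with mass $O(\eta^{-1})$, and of degree $d$ with mass $O(\eta^{-2})$.

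(c) Two factors are replaced as in (a). By (9) the average is a sum of products of two expressions $\langle X_a,G(z)G(z')X_b\rangle$. If $z$ and $z'$ lie in the same disc, such an expression equals
$$\frac1{2\pi i}\oint\frac{\gamma_{ab}(w)\,dw}{(w-z)(w-z')} .$$
If they lie in opposite discs, it equals $\big(\gamma_{ab}(z)-\gamma_{ab}(z')\pm2\pi i\delta_{ab}\big)/(z-z')$. So we obtain monomials of degrees $d-2$, $d-1$ and $d$, with mass $O(\eta^{-2})$.

All the coefficients are deterministic and do not depend on the laws of the test vectors. Therefore, with each $\Xi$ evaluated at $(\eta,\rho')$,
$$\limsup_N|\Delta_{t+1}(P)-\Delta_t(P^+)|\le C\Big(\eta^{-2}(\Xi_{d-2}+\Xi_{d-1}+\Xi_d)+\eta^{-1}\Xi_{d+1}+\sum_{d'=d+3}^{d_*}\Xi_{d'}+\eta^{-2d_*/5}\Big).$$
For large $d_*$, (13) bounds the right side by $C\eta^{-2d/5-\theta-6/5}$.

The points of $P^+$ lie in $\mathcal D(\eta+1/\pi,\rho)$, so the inequality can be iterated. After $S$ steps the remaining difference is $O\big((\eta+S)^{-2d/5}\big)$. Summing and letting $S\to\infty$ gives (13) with $\theta+1/5$. Thus
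$$\Xi_d(\eta,\rho)=O(\eta^{-\infty})\qquad\text{for every }d. \tag{14}$$

*Positivity.* Let $\mu_i$ and $u_i$ be the eigenvalues and eigenvectors at time $N$. Put $A=\operatorname{Im}G_N(i\eta)$ and $\sigma=\nu-\nu_0$, and let $\chi(X)$ be the indicator of $\langle X,AX\rangle\le2\pi$. For integers $r,r'\ge0$ consider
$$J=\iint\chi(X)\chi(X')\,\langle X',AX\rangle^r\langle X,AX'\rangle^{r'}\,d\sigma(X)\,d\sigma(X') .$$
The integrand is bounded by $(2\pi)^{r+r'}$. On the event (10) it is a fixed linear combination of monomials. So (14) gives $\limsup_N\mathbb EJ=O(\eta^{-\infty})$.

On the other hand, expanding $A$ in its eigenbasis writes $J$ as a sum of nonnegative terms. The eigenvalue of $A$ on $u_i$ is at least $1/2\eta$ when $|\mu_i|\le\eta$. Hence
$$\sum\Big|\int\chi(X)\prod_{j=1}^r\langle u_{i_j},X\rangle\prod_{j=1}^{r'}\overline{\langle u_{i'_j},X\rangle}\;d\sigma(X)\Big|^2\le(2\eta)^{r+r'}J ,$$
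where the sum is over all indices whose eigenvalues lie in $[-\eta,\eta]$.

Now let $\eta=\eta_N$ tend to infinity slowly. The right side tends to zero in probability for all $r,r'$, and both $\chi\nu$ and $\chi\nu_0$ have mass $1-o(1)$ in probability. The number of eigenvalues in a fixed interval is tight, by Proposition 2. By the method of moments, the conditional law under $\nu$ of the corresponding overlaps $\langle u_i,X\rangle$ approaches the standard Gaussian law, in probability. Given $G_N$, the test vectors are independent, and the proposition follows. ∎

For Gaussian vectors we need a local form of the universality theorem of [Met]. We use the saddle point method of [Oko].

**Lemma 4.** *Let $l\to\infty$, and let Hermitian matrices $H^{(l)}$ satisfy $\operatorname{tr}(H^{(l)}-l\zeta)^{-1}\to i\pi$ locally uniformly in $\mathbb C^+$. Then the spectra of their compressions to the orthogonal complement of $l$ independent standard Gaussian vectors converge in law to $\mathcal S_\infty$.*

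**Proof.** After an arbitrarily small perturbation the eigenvalues are simple. Let $x,y$ be bounded, with $y$ not an eigenvalue. By the residue theorem, the kernel of Theorem B equals
$$\frac{l}{2\pi i}\int_{\mathcal C_+}\frac{(w-y)^{l-1}}{(w-x)^{l+1}}\,dw+\frac{l}{(2\pi i)^2}\oint_{\mathcal C}\int\frac{(z-y)^{l-1}P(w)}{(w-x)^{l+1}P(z)}\,\frac{dz\,dw}{w-z}.$$
Here $\mathcal C$ is the circle $|w|=l/\pi$, the variable $z$ runs down the line $\operatorname{Re}z=y$, and $\mathcal C_+$ is the part of $\mathcal C$ to the right of this line.

Put $S(\zeta)=l^{-1}\log P(l\zeta)-\log\zeta$. Then $S'\to-i\pi-1/\zeta$ in $\mathbb C^+$. So $S$ has a nondegenerate critical point tending to $i/\pi$. Up to an additive constant,
$$\operatorname{Re}S(\zeta)\to\pi|\operatorname{Im}\zeta|-\log|\zeta|$$
away from the real axis. On the circle this function has strict nondegenerate maxima at $\pm i/\pi$. On the imaginary axis it has strict nondegenerate minima there. Near these points, shift both contours by $o(l)$ so that they cross at the critical points.

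The parts of the contours near the real axis and near infinity are exponentially small, for the following reasons. The function $|P(u+is)|$ increases with $s>0$, which settles the circle. On the line, with $m=-P'/P$, the function
$$s\,\partial_s\log|P(y+is)|=s\operatorname{Im}m(y+is)$$
is increasing. It is therefore less than $l-1$ for $s\le l/10$, and greater than $3l$ for $s\ge l$. So $s^{l-1}/|P(y+is)|$ increases on the first range, and decays at least like $(l/s)^{2l}$ on the second.

The double integral is thus bounded by an exponentially small term plus
$$C\iint\frac{e^{-cl(s^2+s'^2)}}{|s|+|s'|}\,ds\,ds'=O(l^{-1/2}).$$
The single integral converges, locally uniformly in $x$ and $y$, to
$$\frac1{2\pi i}\int_{-i/\pi}^{i/\pi}e^{(x-y)/\zeta}\,\frac{d\zeta}{\zeta^2}=\frac{\sin\pi(x-y)}{\pi(x-y)},$$
the path being the right half-circle. ∎

**Theorem 1.** *Assume* (I) *and* (II). *Insert into $G_N$ one more independent vector $v_0$ of law $\nu$, with an arbitrary real parameter $h_N$. Take $n$ test vectors of law $\nu$. The resulting spectral pairs are regular, and their marked spectra converge in law to $\mathcal M_\infty$.*

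**Proof.** Regularity follows from Proposition 2 and (3), with $v_0$ counted as a test vector.

Fix $l$. At time $N-l$, regard $v_0,v_{N-l+1},\dots,v_N$ as additional test vectors. By Proposition 3 and Lemma 1, the spectral pair of this enlarged family is equivalent to the one in which all its vectors are Gaussian. By regularity and Harnack's inequality, $(\operatorname{Im}\Gamma)^{-1}$ is tight on compact sets. So the equivalence survives the map (4), uniformly in $h_N$. We may therefore assume that all these vectors are Gaussian.

The marks are then independent standard Gaussian vectors, independent of the spectrum. Insert $v_0$ first; this changes $m$ by at most $1/\eta$. By Proposition 2, the trace at the points $l\zeta$ then converges to $i\pi$ in probability, locally uniformly in $\zeta$, as $N\to\infty$ and then $l\to\infty$. Lemma 4 applies to the remaining $l$ insertions. Since $l$ is arbitrary, the theorem follows. ∎

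## 4. Spectral and scattering statistics at high energy

We return to the torus of Sec. 2.

**Theorem 2.** *Fix $n$. There are numbers $\epsilon_N\to0$ such that, for all real $\beta_1,\dots,\beta_{N-1}$,*
$$\limsup_{k\to\infty}\ \sup_{\beta_N\in\mathbb R}\ \operatorname{dist}(\mathcal M_{N,k},\mathcal M_\infty)\le\epsilon_N .$$
*In particular, as $k\to\infty$ and then $N\to\infty$, the unfolded eigenvalues of $H_N$ near $k^2$ converge in law to the sine process. Up to a common phase for each eigenfunction, the values of the corresponding eigenfunctions at $n$ random points converge to independent complex Gaussians, independent of the eigenvalues.*

**Theorem 3.** *Let $U$ be Haar distributed on $U(n)$, and put $r=(4\pi\alpha^2-1)/(4\pi\alpha^2+1)$. For every real sequence $(\beta_j)$,*
$$\lim_{N\to\infty}\limsup_{k\to\infty}\ \operatorname{dist}\big(\Sigma_N(k),\ (rI+U)(I+rU)^{-1}\big)=0 .$$
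*The limit law is the Poisson kernel, whose density with respect to Haar measure is proportional to $|\det(I-r\Sigma)|^{-2n}$. For $\alpha^2=1/4\pi$ it is Haar measure.*

**Proof of Theorems 2 and 3.** Suppose that one of the assertions fails. Then, along a sequence of $N$, there are $\beta_1,\dots,\beta_{N-1}$ and arbitrarily large $k$ for which the distance exceeds a fixed positive number, for some $\beta_N$.

For each such $N$, choose $R$ and then such a $k$ so large that the following hold as $N\to\infty$.

- The differences in Proposition 1 tend to zero in probability.
- With probability $1-o(1)$, the matrix $D$ satisfies (I). This is possible by Lemma 2 and Proposition 1, because the error in Lemma 2 is $O(N^{-1/2})$ at height $\eta\asymp N$.
- With probability $1-o(1)$, the law of $v(q)$ satisfies (II). This is Lemma 3.

Given $W$ and $\vartheta$, the vectors $v(q_j)$ and $v(q'_a)$ are independent and identically distributed. So Theorem 1 applies conditionally, with $N-1$ in place of $N$. Hence the pairs $(m,\Gamma)$ of $H_N$ are regular, and their marked spectra converge to $\mathcal M_\infty$.

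By Lemma 1, $\Gamma(0)$ converges in law to $\pi K_n$. Substituting in (7) gives $(rI-U)(I-rU)^{-1}$, and $-U$ has the same law as $U$. Both distances therefore tend to zero, a contradiction. ∎

A scatterer with parameter $\beta$ is almost invisible for $k\ll\beta$ and acts at full strength for $k\gg\beta$. This allows the two limits to be merged.

**Theorem 4.** *There is a deterministic sequence $\beta_j\to+\infty$ with the following properties. Almost surely, $H_N$ converges in the norm resolvent sense to a self-adjoint operator $H_\infty$ that is bounded below and has discrete spectrum. Its unfolded spectrum*
$$\mathcal S_{\infty,k}=\sum_i\delta_{\varrho(E_i-k^2)}$$
*converges in law to the sine process as $k\to\infty$.*

**Proof.** We may assume $\epsilon_N>0$. Suppose that $\beta_1,\dots,\beta_{N-1}$ have been chosen. By Theorem 2 there is $k_N>k_{N-1}+1$, with $k_0=1$, such that $\operatorname{dist}(\mathcal S_{N,k},\mathcal S_\infty)\le2\epsilon_N$ for all $k\ge k_N$ and all $\beta_N$.

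As $\beta_N\to+\infty$, the Krein formula shows that $H_N\to H_{N-1}$ in the norm resolvent sense and that the bottoms of the spectra converge. Choose $\beta_N\ge N$ so large that, outside an event of probability $2^{-N}$, the following objects for $H_N$ and $H_{N-1}$ differ by at most $2^{-N}$:

- the resolvents at $i$;
- the bottoms of the spectra;
- the unfolded spectra, for all $k\in[1,k_N]$.

By the Borel–Cantelli lemma, the operators are almost surely uniformly bounded below and their resolvents converge in norm. At a real point below all the spectra, the Krein formula shows that the resolvents increase with $N$. Their limit is therefore injective. It is also compact, so it is the resolvent of a self-adjoint operator $H_\infty$ with discrete spectrum.

For $k\in[k_N,k_{N+1}]$ we obtain $\operatorname{dist}(\mathcal S_{\infty,k},\mathcal S_\infty)\le2\epsilon_N+2^{-N}$. ∎

The conjecture of [BGS] is usually stated for one operator, with an average over the energy. That form follows as well. For a bounded continuous function $\Phi$ of a point configuration, and for $N\le\infty$, put
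$$\Phi_{N,T}=3T^{-3}\int_0^T\Phi(\mathcal S_{N,k})\,k^2\,dk .$$

**Proposition 4.** *We have*
$$\lim_{N\to\infty}\limsup_{T\to\infty}\mathbb E\,|\Phi_{N,T}-\mathbb E\Phi(\mathcal S_\infty)|=0 .$$
*For the operator of Theorem 4, $\Phi_{\infty,T}\to\mathbb E\Phi(\mathcal S_\infty)$ in probability.*

**Proof.** Changing $k^2$ by $s/\varrho$, with $s$ bounded, translates the unfolded spectrum by $-s$, up to a dilation tending to the identity. Hence, with an error tending to zero as $T\to\infty$, we may replace $\Phi$ by its average $\Phi^S$ over the translations with $0\le s\le S$. By Theorem 2 or Theorem 4, the required limit is at most $\mathbb E|\Phi^S(\mathcal S_\infty)-\mathbb E\Phi(\mathcal S_\infty)|$. This tends to zero as $S\to\infty$, because the sine process is ergodic [Sos]. ∎

## 5. Examples

All limits below are taken as $k\to\infty$ and then $N\to\infty$. In (1)–(3) we put $\alpha^2=1/4\pi$.

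(1) *One horn.* The scattering phase becomes uniformly distributed on the circle.

(2) *Two horns.* The transmission coefficient $T_{12}=|s_{12}|^2$ becomes uniformly distributed on $[0,1]$. The conductance considered in [BG] is $(e^2/\pi\hbar)\,T_{12}/(1-T_{12})$. It exceeds $xe^2/\pi\hbar$ with limiting probability $1/(1+x)$.

(3) *Two bundles of horns.* Divide the horns into groups of sizes $n_1$ and $n_2$. The total transmission between the groups has limiting mean and variance
$$\frac{n_1n_2}{n},\qquad \frac{n_1^2n_2^2}{n^2(n^2-1)} .$$
For large equal groups the variance tends to $1/16$. These are the universal conductance fluctuations derived in [BM] and [JPB] under the random-matrix hypothesis.

(4) *A single eigenfunction.* Let $\psi$ be the normalized eigenfunction of $H_N$ with the first eigenvalue above $k^2$. Theorem 2 with $n=2$ shows that its moduli at two random points are asymptotically independent. Hence, for every $x>0$,
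$$|\mathbb T|^{-1}\operatorname{vol}\{q:\ |\mathbb T|\,|\psi(q)|^2>x\}\to e^{-x}$$
in probability. This is the intensity distribution of a complex Gaussian wave, as predicted in [Ber].
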